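\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\G}{\Gamma}
\newcommand{\e}{\varepsilon}
\newcommand{\E}{\mathcal{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Sch}{\mathcal{S}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\bs}{\backslash}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Hess}{\operatorname{Hess}}

\begin{document}

\title{On the existence of weak Maass cohomology classes in higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
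\maketitle

\begin{abstract}
The exponentially growing part of a weak Maass form for $SL(2,\Z)$ can be prescribed freely, apart from finitely many conditions imposed by cusp forms. Miatello and Wallach conjectured that growing eigenfunctions do not exist in higher rank, and Miller and Trinh ruled out growing Whittaker functions in eigenfunctions of exponential growth for $SL(3,\Z)$. We show that the existence theorem nevertheless holds for $SL(n,\Z)$, and for every Chevalley group, once eigenfunctions are replaced by cohomology classes of the eigenvalue equations in degree one less than the rank.

In this degree, classes of exponential growth have finite principal parts, and cusp forms give the only obstruction to prescribing them. In every lower degree, exponential growth and moderate growth give the same cohomology. For $SL(3,\Z)$ the new classes remain nontrivial when all growth conditions are dropped. As a consequence, every eigenvalue is attained by infinitely many independent, rapidly decreasing eigenfunctions defined near infinity on $SL(3,\Z)\bs SL(3,\R)/SO(3,\R)$.
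\end{abstract}

\section{Introduction}\label{sec:intro}

The $j$-function belongs to an infinite-dimensional family. A Laplace eigenfunction for $SL(2,\Z)$ of at most exponential growth (a weak Maass form) has an expansion
\begin{equation}\label{weakmaass}
f(x+iy)\ =\ f_0(y)+\sum_{k\neq0}\sqrt y\,\bigl(a_kK_\nu(2\pi|k|y)+b_kI_\nu(2\pi|k|y)\bigr)e^{2\pi ikx}
\end{equation}
in which only finitely many $b_k$ are nonzero. This {\em principal part} $(b_k)$ can be chosen at will, provided that it annihilates the Fourier coefficients of the cusp forms having the same eigenvalue. Existence theorems of this kind \cite{Niebur,Borcherds,BF} underlie the theories of Borcherds products and mock modular forms.

The corresponding literature in higher rank is concerned with nonexistence. The G\"otzky-K\"ocher principle excludes growing holomorphic Hilbert and Siegel modular forms. Miatello and Wallach \cite{MW} conjectured that eigenfunctions for irreducible lattices of higher rank always have moderate growth, and proved this for certain quotients of products of hyperbolic spaces. Miller and Trinh \cite{MT} showed that an eigenfunction for $SL(3,\Z)$ of at most exponential growth, with eigenvalue in general position, has no growing Whittaker function in its Fourier expansion.

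The purpose of this paper is to prove the existence theorem in every rank. In rank $r$ the eigenvalue equations form an overdetermined system of $r$ equations, and eigenfunctions are only the cohomology of this system in degree $0$. We will find the analogs of (\ref{weakmaass}) in degree $r-1$.

Let $G$ be a simply connected simple Chevalley group of rank $r$, for example $SL(r+1)$. Let $\G=G(\Z)$, write $G(\R)=NAK$, and put $X=G(\R)/K$. The ring $\mathbb D$ of invariant differential operators on $X$ is a polynomial ring in generators $D_1=\Delta,D_2,\dots,D_r$, whose principal symbols are basic invariants $P_j$ of degrees $d_j$. Fix an arbitrary Satake parameter $\lambda\in\mathfrak a_\C^*$, and let $c_j$ be the eigenvalue of $D_j$ on $a^{\lambda+\rho}$. For a $\mathbb D$-module $V$, let $H^i(V)$ be the cohomology of the Koszul complex
\begin{equation}\label{koszul}
V^{(i)}\ =\ V\otimes\textstyle\bigwedge^i\C^r,\qquad d\ =\ \sum_{j}(D_j-c_j)\,e_j\wedge\,.
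\end{equation}
Thus $H^0(V)$ is the joint eigenspace. An element of $H^{r-1}(V)$ is an $r$-tuple with $\sum_j(D_j-c_j)F_j=0$, taken modulo the obvious solutions $F_j=\sum_i(D_i-c_i)F_{ij}$, $F_{ij}=-F_{ji}$.\footnote{By \cite{KS}, $H^i(C^\infty(\G\bs X))$ is also the group cohomology of $\G$ with coefficients in the joint eigenspace on $X$. We will not use this.}

Let $\alpha_1,\dots,\alpha_r$ be the simple roots, $y_j=a^{\alpha_j}$, and $|y|=\max y_j$. We measure height by the power of $a^\rho$ which is homogeneous of degree one,
\[
h\ =\ y_1^{\theta_1}\cdots y_r^{\theta_r},\qquad \theta_j>0,\quad \textstyle\sum\theta_j=1 .
\]
It equals $y$ for $SL(2)$ and $\sqrt{y_1y_2}$ for $SL(3)$. Given a positive function $w(y)$, let $\E[w]$ be the space of $F\in C^\infty(\G\bs X)$ for which there is a $C$ such that
\begin{equation}\label{growth}
|uF|\ \ll_u\ |y|^C\,e^{Cw(y)}\quad\text{on a Siegel set, for all }u\in U(\mathfrak g).
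\end{equation}
Then $\M=\E[1]$ is the space of functions of uniform moderate growth, and $\E=\E[h]$ is our space of functions of {\em exponential growth}.

Principal parts are defined by a Wronskian. The characters of $N(\Z)\bs N$ are $\psi_k=e^{2\pi i\sum k_jx_j}$, $k\in\Z^r$, and $k$ is called {\em generic} if no $k_j$ vanishes. Let $W(y)$ be the decaying spherical Whittaker function with parameter $-\lambda$, and for generic $k$ put $W_k(na)=\psi_k(n)^{-1}W(|k_1|y_1,\dots,|k_r|y_r)$. If $F\in\E^{(r-1)}$ and $dF$ has moderate growth, set
\begin{equation}\label{bdef}
b_k(F)\ =\ \int_{N(\Z)\bs X}d(\chi F)\,W_k\,,
\end{equation}
where $\chi$ is a smooth cutoff to the region in which all the $y_j$ are large. For $SL(2)$ this is a nonzero multiple of the coefficient $b_k$ in (\ref{weakmaass}). Let $\mathcal P$ be the space of finitely supported functions of generic $k$ which are invariant under the sign changes coming from $T(\Z)$, where $T$ is the split maximal torus. Finally, let $\mathcal C_{-\lambda}$ be the finite-dimensional space of cusp forms on $\G\bs X$ with parameter $-\lambda$. The generic Fourier coefficients of $\phi\in\mathcal C_{-\lambda}$ have the form $a_k(\phi)W_k$.

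\begin{thm}\label{thm:main}
For every $\lambda$, the map $H^i(\M)\to H^i(\E)$ is an isomorphism of finite-dimensional spaces when $i<r-1$, and there is an exact sequence
\begin{equation}\label{exactseq}
0\to H^{r-1}(\M)\to H^{r-1}(\E)\xrightarrow{\ b\ }\mathcal P\to\mathcal C_{-\lambda}^{\,*}\to H^r(\E)\to0,
\end{equation}
in which $(b_k)\in\mathcal P$ is sent to the functional $\phi\mapsto\sum_kb_ka_k(\phi)$. In particular $H^{r-1}(\E)$ is infinite-dimensional, and $(b_k)$ is the principal part of a class if and only if $\sum_kb_ka_k(\phi)=0$ for all $\phi\in\mathcal C_{-\lambda}$.
\end{thm}

Cusp forms for $SL(n,\Z)$ are determined by their generic coefficients \cite{Shalika}. We therefore obtain an analog of the theorem of Bruinier and Funke \cite{BF} that every cusp form is a shadow:

\begin{cor}\label{cor:shadow}
For $\G=SL(n,\Z)$ one has $H^{n-1}(\E)=0$. In particular every Maass cusp form with parameter $\lambda$ equals $\sum_j(D_j-c_j)F_j$ for some automorphic functions $F_j$ of exponential growth.
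\end{cor}

Our second result shows that the growth rate $e^{Ch}$ is exactly the one at which new classes appear, and that they exist for every larger order of growth.

\begin{thm}\label{thm:order}
If $0<\kappa<1$, then $H^i(\M)\to H^i(\E[h^\kappa])$ is an isomorphism for all $i$. If $\kappa\ge1$, then $H^{r-1}(\E[h^\kappa])$ is infinite-dimensional.
\end{thm}

It is natural to ask whether the classes of Theorem~\ref{thm:main} become coboundaries once arbitrary growth is allowed. For the quotient studied in \cite{MT} they do not.

\begin{thm}\label{thm:sl3}
Let $\G=SL(3,\Z)$. For every $\lambda$ the map $H^1(\E)\to H^1(C^\infty(\G\bs X))$ is injective, and the latter space is Hausdorff and infinite-dimensional.
\end{thm}

By duality this has a consequence for eigenfunctions themselves: Hartogs extension across compact sets fails on this quotient.

\begin{cor}\label{cor:germs}
Let $\G=SL(3,\Z)$. For every $\lambda$, the rapidly decreasing joint eigenfunctions with parameter $\lambda$, each defined outside some compact subset of $\G\bs X$, span an infinite-dimensional space of germs at infinity.
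\end{cor}

We do not know whether Theorem~\ref{thm:sl3} holds for $SL(n,\Z)$ with $n\ge4$. The estimate used to prove it also shows that eigenfunctions for $SL(3,\Z)$ have moderate growth, as Miatello and Wallach predicted, but our concern here is with existence.

The closest precedent for Theorem~\ref{thm:main} is holomorphic. Lan \cite{Lan} extended K\"ocher's principle to the coherent cohomology of Shimura varieties in degrees below $c-1$, where $c$ is the codimension of the boundary, and showed that it fails in degree $c-1$. For Hilbert modular groups, Bruinier \cite{Bruinier} used finite sums of growing Whittaker functions as substitutes for the missing weak Maass forms. Cohomology of lattices with coefficients in principal series was studied by Bunke and Olbrich \cite{BO} in rank one, and its cuspidal part by Deitmar and Hilgert \cite{DH}. The finite-dimensionality of $H^i(\M)$ is due to Franke \cite{Franke}. Our contraction onto constant terms follows the pattern of Borel's regularization theorems \cite{BorelReg}, combined with Agmon's weighted estimates \cite{Agmon}. The reduction to the boundary in Section~\ref{sec:estimates} is the one familiar from the $\bar\partial$-Neumann problem \cite{Hor66}.

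Section~\ref{sec:fourier} reduces the computation of $H^i(\E/\M)$ to a single generic Fourier mode, which is treated in Section~\ref{sec:whittaker}. Theorems~\ref{thm:main} and \ref{thm:order} are proved in Section~\ref{sec:proofmain}. Section~\ref{sec:estimates} contains the boundary estimate for $SL(3)$, from which Theorem~\ref{thm:sl3} and its corollary are deduced in Section~\ref{sec:proofsl3}.

\section{Fourier expansions on $\G\bs X$}\label{sec:fourier}

Call $V$ {\em acyclic} if $H^i(V)=0$ for all $i$. Each $D_j-c_j$ acts by zero on Koszul cohomology. Hence $V$ is acyclic as soon as some operator $\sum A_j(D_j-c_j)$, with the $A_j$ commuting with $\mathbb D$, is bijective on it.

We use the following consequences of reduction theory \cite{Borel}. Let $\varpi_j$ be the basis of $\mathfrak a$ dual to the $\alpha_j$. For a nonempty $I\subset\{1,\dots,r\}$ let $Z_I=\sum_{i\in I}\varpi_i$. Consider the standard parabolic subgroup whose Levi factor centralizes $Z_I$; let $N_I$ be its unipotent radical and $\G_I$ its intersection with $\G$. On a Siegel set, the $y_j$ agree up to bounded factors with smooth functions on $\G_IN_I\bs X$ which have bounded logarithmic derivatives of all orders, and which scale in the same way under left translation by $\exp(tZ_I)$. We denote these by $y_j$ as well, and put
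\[
s_I=\min_{i\in I}y_i,\qquad R_I(L)\ =\ \{\,s_I>L,\ \ s_I>Ly_j\text{ for all }j\notin I\,\}\ \subset\ \G_I\bs X .
\]
For large $L$ the set $R_I(L)$ embeds in $\G\bs X$, and distinct $I$ of the same cardinality have disjoint images. A unit ball centered in a Siegel set covers its image in $\G\bs X$ at most $O(|y|^{C})$ times.

Suppose that $w'\le w$ are weights whose ratio is bounded on $R_I(L)-R_I(L')$ for all large $L<L'$. Let $Q_I(w,w')$ be the space of functions in $\E[w]$ supported in $R_I(L)$, modulo those in $\E[w']$. It does not depend on $L$, since cutting off to a smaller region changes a function by an element of $\E[w']$. All the weights used below satisfy $w\gg1$ and $|\nabla w|\ll w$ on $R_I(L)$, and are nondecreasing in each $y_j$.

It is convenient to replace $\min y_j$ by the comparable smooth function
\[
s\ =\ (y_1^{-1}+\dots+y_r^{-1})^{-1}.
\]
Let $Q$ be the quotient $Q_{\{1,\dots,r\}}(s,1)$, formed on $N(\Z)\bs X$ instead of $T(\Z)N(\Z)\bs X$. Then $\E[s]/\M=Q^{T(\Z)}$. Let $Q_k\subset Q$ be the summand consisting of functions $\psi_k(n)f(a)$.

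\begin{lem}\label{lem:constant}
The $N_I$-invariant part of $Q_I(w,w')$ is acyclic. So is $Q_k$ when $k$ is not generic.
\end{lem}

\begin{proof}
Let $Z=Z_I$, and let $\partial_Z$ be the derivative along left translation by $\exp(tZ)$. It commutes with $\mathbb D$, and it preserves (\ref{growth}) for $N_I$-invariant functions. On such functions $\mathbb D\cong S(\mathfrak a)^\Omega$, $\Omega$ the Weyl group, acts through the ring of invariant operators of the Levi factor. In that ring $Z$ acts as $\partial_Z-\rho(Z)$. Now $Z$ is a root of $\prod_{\omega\in\Omega}(t-\omega Z)$, whose coefficients lie in $S(\mathfrak a)^\Omega$. Therefore
\[
\prod_{\omega\in\Omega}\bigl(\partial_Z-(\omega\lambda+\rho)(Z)\bigr)
\]
has the form $\sum A_j(D_j-c_j)$. On functions supported in $R_I(L)$, a factor $\partial_Z-z$ has the inverse
\[
f\ \mapsto\ \int_0^\infty e^{zt}f(\exp(-tZ)x)\,dt .
\]
The integrand vanishes for $t>\log|y|$ and the weights are monotone, so this inverse preserves both $\E[w]$ and $\E[w']$. If $k_j=0$, the same argument applies to $Q_k$ with $Z=\varpi_j$.
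\end{proof}

\begin{lem}\label{lem:agmon}
1) Suppose that $\sup_{R_I(L)}w/s_I\to0$ as $L\to\infty$. Then $\Delta-c_1$ is bijective on the part of $Q_I(w,w')$ whose constant term along $N_I$ vanishes.

2) $\Delta-c_1$ is bijective on $Q/\bigoplus_{k\in\Z^r}Q_k$.
\end{lem}

\begin{proof}
In case 1) let $\Pi$ be the projection which removes the constant term, and let $\sigma=s_I$. In case 2) let $\Pi$ remove the modes $\psi_k$ with $|k|\le B$, and let $\sigma=s\min(B,s)$. Functions $v=\Pi v$ on $R_I(L)$ satisfy
\begin{equation}\label{poincare}
\int|\nabla v|^2\ \gg\ \int\sigma^2|v|^2 .
\end{equation}
This is Poincar\'e's inequality along the compact unipotent orbits. Indeed, lengths on the $N_I$-orbits are $O(s_I^{-1})$ times those of a fixed metric, and lengths on the $[N,N]$-orbits are $O(s^{-2})$ times those of a fixed metric.

Let $f=\Pi f\in\E[w]$ be supported in $R_I(L)$. Put $\Phi=C(\log|y|+w)$, with $C$ so large that $e^{-\Phi}f$ is square integrable. The constant $C$ can be kept fixed as $L$ and $B$ increase, and increasing them does not change the class of $f$. We may thus assume that $|\nabla\Phi|^2+|c_1|$ is as small a multiple of $\sigma^2$ as we like. By (\ref{poincare}), the form
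\[
\int\nabla(e^{\Phi}v)\cdot\nabla(e^{-\Phi}\bar v')+c_1v\bar v'
\]
is then bounded on $\Pi H^1_0(R_I(L))$. It is also coercive, since its real part for $v'=v$ is $\int|\nabla v|^2-(|\nabla\Phi|^2-\operatorname{Re}c_1)|v|^2$. The Lax-Milgram lemma gives a unique $F\in e^\Phi\,\Pi H^1_0$ with $(\Delta-c_1)F=f$. By elliptic regularity on unit balls in $X$, $F$ satisfies (\ref{growth}) on $R_I(L')$ for $L'/L$ large. Cutting $F$ off proves surjectivity.

Now suppose that $F=\Pi F\in\E[w]$ is supported in $R_I(2L)$ and that $f=(\Delta-c_1)F\in\E[w']$. Solving with the weight $w'$ produces a second solution. For large $C$ both solutions lie in $e^\Phi\,\Pi H^1_0$, so they coincide and $F\in\E[w']$.
\end{proof}

\begin{prop}\label{prop:reduction}
The quotient $\E[h^\kappa]/\M$ is acyclic for $0<\kappa<1$, and inclusion induces an isomorphism
\[
\Bigl(\bigoplus_{k\text{ generic}}H^i(Q_k)\Bigr)^{T(\Z)}\ \cong\ H^i(\E/\M).
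\]
\end{prop}

\begin{proof}
Order the coordinates as $y_{(1)}\ge\dots\ge y_{(r)}$ and put
\[
h_m\ =\ \prod_j\min(y_j,y_{(m+1)})^{\theta_j},\qquad0\le m\le r-1 .
\]
Then $h_0=h$ and $h_{r-1}\asymp s$. Let $\kappa\le1$ and $1\le m\le r-1$. The weights $h_{m-1}$ and $h_m$ are comparable wherever $y_{(m)}/y_{(m+1)}$ is bounded, so
\[
\E[h_{m-1}^\kappa]/\E[h_m^\kappa]\ =\ \bigoplus_{|I|=m}Q_I(h_{m-1}^\kappa,h_m^\kappa).
\]
Since $m<r$, we have $h_{m-1}\ll L^{-\min\theta_j}s_I$ on $R_I(L)$. Each summand is therefore acyclic by Lemma~\ref{lem:constant} and part 1) of Lemma~\ref{lem:agmon}. This allows us to replace $h^\kappa$ by $s^\kappa$. If $\kappa<1$, the same two statements apply once more with $I=\{1,\dots,r\}$. If $\kappa=1$, use part 2) of Lemma~\ref{lem:agmon} and the second assertion of Lemma~\ref{lem:constant}.
\end{proof}

\section{Spherical Whittaker functions}\label{sec:whittaker}

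We recall two standard facts. For every parameter, the spherical Whittaker functions of moderate growth for a given generic character form a one-dimensional space \cite{Jacquet,Shalika}, \cite[Chapter 15]{Wallach}. Moreover $W$ and its derivatives satisfy
\begin{equation}\label{Wdecay}
|W(y)|\ \ll\ e^{-c|y|}\prod_j(1+y_j^{-1})^C
\end{equation}
for some $c>0$. This is Agmon's estimate, since $\Delta$ acts on Whittaker functions as a Schr\"odinger operator with potential comparable to $|y|^2$.

Translating by an element of the adjoint torus, we may take $k=(1,\dots,1)$. We identify $\psi_k(n)f(a)$ with $f\in C^\infty(A)$, on which the $D_j$ act as the quantum Toda operators. Write $\partial$ for derivatives in the variables $\log y_j$, and put
\[
\Sch=\{f:\ y^\beta\partial^\gamma f\text{ is bounded for all }\gamma\text{ and all }\beta\in\Z^r\},\qquad\T=\bigcup_{C>0}e^{Cs}\Sch .
\]
Condition (\ref{growth}) amounts to a bound on all $y^\beta\partial^\gamma f$ with $\beta\ge0$. Hence cutting off to the region where $s$ is large identifies $\T/\Sch$ with $Q_k$.

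\begin{prop}\label{prop:toda}
The module $\T$ is acyclic. One has $H^i(\Sch)=0$ for $i<r$, and $f\mapsto\int fW\,a^{-2\rho}da$ is an isomorphism $H^r(\Sch)\cong\C$. Consequently, for generic $k$, $H^i(Q_k)=0$ if $i\neq r-1$, and $F\mapsto\int dF\,W_k$ is an isomorphism $H^{r-1}(Q_k)\cong\C$.
\end{prop}

We will conjugate the complex by $e^\Phi$, where
\[
\Phi\ =\ \tau\log h+Cs,
\]
$C$ is fixed, and $\tau$ is large. Write $\mathfrak g=\mathfrak k\oplus\mathfrak p$, and let $\mathfrak p_\alpha=\mathfrak p\cap(\mathfrak g_\alpha+\mathfrak g_{-\alpha})$. If $\tau$, the $y_j$ and the cotangent variable $\eta\in\mathfrak a$ are all given degree one, the leading symbol of $e^{-\Phi}(D_j-c_j)e^\Phi$ is
\begin{equation}\label{symbol}
p_j=P_j(\xi),\qquad\xi\ =\ H+i\eta+i\sum_l y_lE_l,\qquad H=\nabla\Phi\in\mathfrak a,
\end{equation}
for certain fixed nonzero $E_l\in\mathfrak p_{\alpha_l}$. The $p_j$ vanish simultaneously exactly when $\xi$ is nilpotent.

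\begin{lem}\label{lem:symbol}
1) If $C$ is sufficiently large, then $\sum_j|p_j|^{1/d_j}\gg\tau+|y|+|\eta|$ everywhere.

2) If $C=0$, the same bound holds outside a region of the form $y_1,\dots,y_r\asymp\tau$, $|\eta|\ll\tau$. At each common zero of the $p_j$, the Hermitian matrix $\frac1i\{\bar p_j,p_l\}$ is positive definite.
\end{lem}

\begin{proof}
Regard $H,\eta\in\mathfrak a$ and $y_l\ge0$ in (\ref{symbol}) as independent variables. If $\xi$ is nilpotent then $\langle\xi,\xi\rangle=0$, so $|H|^2=|\eta|^2+|\sum y_lE_l|^2$. If in addition $y_j=0$, then $\xi$ commutes with $\varpi_j$, which forces $\langle H,\varpi_j\rangle=0$. By compactness, for each $c>0$ there is a $c'>0$ such that a nonzero nilpotent $\xi$ with $\langle H,\varpi_j\rangle\ge c|H|$ has $y_j\ge c'|H|$.

For our weight, $|H|\asymp\tau+Cs$ and $\langle H,\varpi_j\rangle=\tau\theta_j+Cs^2/y_j$. If $y_j$ is the smallest coordinate, then $\langle H,\varpi_j\rangle\gg|H|$ and $y_j\ll|H|/C$, with constants independent of $C$. Part 1) follows by homogeneity and compactness. If $C=0$, then $\langle H,\varpi_j\rangle\gg|H|\asymp\tau$ for every $j$, which gives the first assertion of 2).

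For the second, let $P$ be a nonzero linear combination of the $P_j$, with symbol $p$, and let $v=\nabla P(\xi)\in\mathfrak p_\C$. The bracket $\{\bar p,p\}$ may be computed on $T^*X$, before reducing by $N$. There $p=P(\nabla\Phi+i\eta)$ with $\eta\in\mathfrak p$. Since $P$ is a parallel tensor, in normal coordinates we have $\partial_\eta p=iv$ and $\partial_xp=(\Hess\Phi)v$. As $\Phi=\langle H,\log a\rangle$, the formula for the Hessian of a Busemann function gives
\begin{equation}\label{levi}
\tfrac1i\{\bar p,p\}\ =\ -2\Hess\Phi(v,\bar v)\ =\ 2\sum_{\alpha>0}\alpha(H)\,|v_\alpha|^2,
\end{equation}
where $v_\alpha$ is the $\mathfrak p_\alpha$-component of $v$. Every $\alpha(H)$ is positive, because $H$ is a positive multiple of $\rho$. Since no $y_l$ vanishes, $\xi$ is a regular nilpotent element. By Kostant's theorems \cite{Kostant}, the $\nabla P_j(\xi)$ form a basis of its centralizer, and this centralizer consists of nilpotent elements. Thus $v$ is a nonzero nilpotent element. It cannot lie in $\mathfrak a_\C$, so (\ref{levi}) is positive.
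\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:toda}]
Let $C$ be either $0$ or large. Put $\mu=\tau+|y|$ and
\[
\|f\|_m^2\ =\ \sum_{|\gamma|\le m}\|\mu^{m-|\gamma|}\partial^\gamma f\|_{L^2(A)}^2 .
\]
Measure the coefficient of $e_{j_1}\wedge\dots\wedge e_{j_i}$ in the norm with index $m-d_{j_1}-\dots-d_{j_i}$, where $m\ge m_0=\sum d_j$. The conjugated differential, still denoted $d$, is then bounded. We claim there is an operator $\mathcal K$ of degree $-1$, bounded for every $m$, such that
\begin{equation}\label{homotopy}
d\mathcal K+\mathcal Kd\ =\ 1+\mathcal R,
\end{equation}
where $\mathcal R$ raises the Sobolev index by one and has norm $O(\tau^{-1/6})$ for $m=m_0$. The norm bound is asserted in all degrees if $C$ is large, and in degrees less than $r$ if $C=0$.

Cover $A$ by unit cubes. On each cube use the semiclassical calculus \cite[Chapter 4]{Zworski}, taking $\hbar^{-1}$ to be the value of $\mu$ at the center, and rescale $p_j$ by $\hbar^{d_j}$. Let $\iota_j$ denote contraction with $e_j$. Away from the common zeros of the $p_j$, the symbol
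\[
\mathsf k\ =\ \Bigl(\sum_j|p_j|^2\langle\eta\rangle^{-2d_j}\Bigr)^{-1}\sum_j\bar p_j\langle\eta\rangle^{-2d_j}\iota_j
\]
is a homotopy for the symbol complex. On cubes where the lower bound of Lemma~\ref{lem:symbol} holds, $\Op(\mathsf k)$ satisfies (\ref{homotopy}) with a remainder of order $-1$ and size $O(\hbar)$.

If $C=0$ a bounded number of cubes remain. On these we may take $\hbar=1/\tau$, and the $p_j$ become fixed functions of $y/\tau$ and $\eta$. They Poisson commute, so by Lemma~\ref{lem:symbol} their common zeros are nondegenerate, and hence finite in number. At such a zero, let $d_0$ be the Koszul differential formed from the quantizations of the linear parts of the $p_j$. By the positivity in Lemma~\ref{lem:symbol}, after a linear change of basis these quantizations are $\hbar^{1/2}$ times the creation operators $z_1,\dots,z_r$ on Fock space. The Laplacian of the Koszul complex of the $z_j$ equals $\sum z_j\partial_{z_j}+r-i$ in degree $i$. Hence there is an operator $\mathcal K_0$ of norm $O(\hbar^{-1/2})$ with $d_0\mathcal K_0+\mathcal K_0d_0=1$ in degrees less than $r$.

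Let $\zeta$ be a phase space cutoff at scale $\hbar^{1/3}$, equal to $1$ near the zero. Then $d\Op(\zeta)-\Op(\zeta)d_0$ and $\Op(\zeta)d-d_0\Op(\zeta)$ are $O(\hbar^{2/3})$. Summing over the zeros, form
\[
\sum\Op(\zeta)\mathcal K_0\Op(\zeta)\ +\ \Op\bigl((1-\textstyle\sum\zeta^2)\,\mathsf k\bigr).
\]
This satisfies (\ref{homotopy}) on the cube, with errors $O(\hbar^{2/3-1/2})$ from the first term and $O(\hbar^{1-2/3})$ from the second. Patching the cubes together with a partition of unity adds errors $O(\hbar^{1/2})$. Since $\hbar\le1/\tau$, the claim follows.

Let $\mathcal H_\tau$ be the Fr\'echet space of those $f$ with $\|e^{-\Phi}f\|_m<\infty$ for all $m$. For large $\tau$, $1+\mathcal R$ is invertible for $m=m_0$ in the stated degrees. It is then invertible for every $m$, because $\mathcal R$ is smoothing by one order. Since it commutes with $d$, $H^i(\mathcal H_\tau)=0$ in those degrees. When $C=0$ we also have $d=d(1+\mathcal R)^{-1}\mathcal Kd$ in degree $r-1$, so $d$ has closed range in degree $r$. A continuous functional on $H^r(\mathcal H_\tau)$ is a Whittaker function of moderate growth with parameter $-\lambda$, hence a multiple of $W$.

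The spaces $\mathcal H_\tau$ decrease with $\tau$, the inclusions are dense, and their intersection is $e^{Cs}\Sch$. In degrees less than $r$ the cocycles are coboundaries, so their inclusions are dense too. By the Mittag-Leffler argument, an element of the intersection which is a coboundary in every $\mathcal H_\tau$ is a coboundary in the intersection. This proves that $\T$ is acyclic, that $H^i(\Sch)=0$ for $i<r$, and that pairing with $W$ is injective on $H^r(\Sch)$. This pairing is clearly nonzero. The last assertion comes from the long exact sequence of $\Sch\subset\T$.
\end{proof}

\begin{rem}
Although we will not need this, the classes can be written in terms of growing Whittaker functions. Let $M$ be any Whittaker function with parameter $\lambda$, and let $\beta_j$ be a smooth step function of $y_j/y_r$. Then
\[
F\ =\ d\bigl(\beta_1\,d(\beta_2\cdots d(\beta_{r-1}M))\bigr)
\]
is a cocycle supported in a tube around the line $y_1=\dots=y_r$, and $d(\chi F)$ has compact support. The integral (\ref{bdef}) is the Poincar\'e duality pairing of $M$ with $W$, viewed as sections of dual local systems on $A$. Summing $\chi F$ over $N(\Z)\bs\G$ gives a locally finite replacement for the Poincar\'e series of \cite{Niebur,MW}.
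\end{rem}

\section{Proofs of Theorems~\ref{thm:main} and \ref{thm:order}}\label{sec:proofmain}

We first describe $H^i(\M)$. Let $\mathfrak m$ be the ideal generated by the $D_j-c_j$; note that $\mathbb D\cong Z(\mathfrak g)$ because $G$ is split. Franke \cite[\S4 and Theorem 16]{Franke} proved that the higher derived functors of the functor of $\mathfrak m$-power torsion vanish on the functions of uniform moderate growth. Hence $H^i(\M)=H^i(\mathcal A)$, where $\mathcal A\subset\M$ is the torsion submodule. By Harish-Chandra's finiteness theorem $\mathcal A$ has finite-dimensional socle. It is therefore Artinian, and every $H^i(\M)$ is finite-dimensional.

In particular $\mathfrak m\M$ is closed in the LF-space $\M$, by the open mapping theorem. A continuous functional on $\M$ is a distribution on $\G\bs X$. If it is a joint eigenfunction outside a compact set, then it decreases rapidly: by the mean value property its value at $x$ is its pairing with a bump function centered at $x$, and these bumps remain bounded in $\M$ after multiplication by any power of $|y(x)|$. The rapidly decreasing automorphic forms are precisely the cusp forms. Thus integration gives
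\begin{equation}\label{top}
H^r(\M)\ \cong\ \mathcal C_{-\lambda}^{\,*}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
In (\ref{bdef}) take $\chi$ to be a function of $s$ which equals $0$ for $s\le L$ and $1$ for $s\ge2L$. Where $s\asymp L$ we have $h\ll|y|^{1-\min\theta_j}$, so the decay (\ref{Wdecay}) dominates the growth of any element of $\E$. Hence the integral of $d(\chi F)=\chi\,dF+[d,\chi]F$ against $W_k$ converges. Integration by parts shows that it is independent of $\chi$ and vanishes for $F\in\M^{(r-1)}$. It also vanishes for $F=dF'$, since $d(\chi\,dF')=-d([d,\chi]F')$. So $b$ is defined on $H^{r-1}(\E/\M)$.

By Propositions~\ref{prop:reduction} and \ref{prop:toda}, $H^i(\E/\M)=0$ for $i\ne r-1$, and $b$ is an isomorphism of $H^{r-1}(\E/\M)$ with $\mathcal P$. The long exact sequence and (\ref{top}) now give the theorem, apart from the formula for the connecting map. To obtain it, represent a class by a finite sum $F$ of generic modes supported where $\chi=1$. For $\phi\in\mathcal C_{-\lambda}$, the integral $\int_{\G\bs X}dF\,\phi$ is then a fixed positive multiple of
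\[
\int_{N(\Z)\bs X}dF\,\phi\ =\ \sum_kb_k(F)\,a_k(\phi).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:order}]
Only the case $\kappa>1$ remains. As $H^r(\M)$ is finite-dimensional, it suffices to show that $H^{r-1}(\E[h^\kappa]/\M)$ is infinite-dimensional. Let $\kappa'=\kappa/(\kappa-1)$. By Proposition~\ref{prop:toda} there is a $v\in\T^{(r-1)}$ with $dv\in\Sch$ and $\int dv\,Wa^{-2\rho}da=1$. For $m\ge1$ put $\mathbf m=(m,\dots,m)$ and $v_m(na)=\psi_{\mathbf m}(n)v(my)$. Given a sequence $t_m=O(e^{-m^{\kappa'}})$, let $F$ be the sum of the $T(\Z)$-translates of $\chi\sum_mt_mv_m$. All derivatives of $v_m$ are $O(e^{Cms})$, and $Cms\le\frac12m^{\kappa'}+C's^\kappa$. Hence $F\in\E[h^\kappa]^{(r-1)}$ and $dF\in\M$. We will show that the class of $F$ vanishes only if $t_m=O(e^{-2m^{\kappa'}})$, which is enough.

Let $\chi_1$ be a second cutoff in $s$, supported where $\chi=1$. Let $\beta$ be a fixed function of $h/Y$ which equals $1$ for $h\le Y$ and $0$ for $h\ge2Y$. Consider the truncated principal part
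\[
b_{m,Y}(F)\ =\ -\int_{N(\Z)\bs X}\chi_1\,([d,\beta]F)\,W_{\mathbf m}.
\]
Since $\beta v_m$ decreases rapidly, $-\int([d,\beta]v_m)W_{\mathbf m}=\int\beta\,dv_m\,W_{\mathbf m}$. As $Y\to\infty$ this is asymptotic, uniformly in $m$, to the Jacobian of $y\mapsto y/m$, which is at least $1$. By (\ref{Wdecay}), inserting $\chi_1$ does not affect this. Hence $|b_{m,Y}(F)|\gg|t_m|$ for large $Y$.

Now suppose $F=F_0+dF_1$, with $F_0$ of moderate growth and $F_1\in\E[h^\kappa]^{(r-2)}$. By (\ref{Wdecay}), $b_{m,Y}(F_0)\ll e^{-cmY}$. Integration by parts gives
\[
b_{m,Y}(dF_1)\ =\ -\int([d,\chi_1][d,\beta]F_1)\,W_{\mathbf m}.
\]
This integrand is supported where $h\asymp Y$ and $s\asymp1$, and there $|y|\gg Y^{1+\delta}$ for some $\delta>0$. Altogether
\[
|t_m|\ \ll\ e^{-cmY}+e^{CY^\kappa-cmY^{1+\delta}}.
\]
Taking $Y=(2/c)\,m^{1/(\kappa-1)}$ gives $t_m=O(e^{-2m^{\kappa'}})$.
\end{proof}

\section{Estimates on horospheres for $SL(3)$}\label{sec:estimates}

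From now on $G=SL(3)$. We identify each tangent space of $X=NA$, by left translation, with the space $\mathfrak p$ of traceless symmetric matrices, and take $P_1=\tr\xi^2$ and $P_2=\tr\xi^3$.

We begin by smoothing the height. Fix a large $u_0$, and for large $L$ choose a smooth function $g$ with $-\frac14\le g'\le0$, such that $g'=-\frac14$ on $(-\infty,u_0]$, $g=0$ on $[u_0+L,\infty)$, and $g''=O(1/L)$. On a Siegel set put
\[
\ell\ =\ \log h+g(\log y_1)+g(\log y_2).
\]
Where $\log y_1\le u_0$ and $y_2$ is large, $\ell$ is a constant plus $\frac14\log(y_1y_2^2)$, which is invariant under the corresponding maximal parabolic subgroup of $\G$. The same holds with $y_1$ and $y_2$ exchanged. So $\ell$ is a smooth function on the complement of a compact subset of $\G\bs X$, and $\ell=\log h+O(1)$.

For large $t$ let $\Sigma=\Sigma_t\subset X$ be the level set $\ell=t$. At a point of the Siegel set, its unit normal $H=\nabla\ell/|\nabla\ell|$ lies in the closed positive chamber of $\mathfrak a$. As in (\ref{levi}), its second fundamental form $B=-\Hess\ell/|\nabla\ell|$ satisfies
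\begin{equation}\label{secondform}
B(v,\bar v)\ =\ B_H(v)+O(|v|^2/L),\qquad B_H(v)=\sum_{\alpha>0}\alpha(H)|v_\alpha|^2 .
\end{equation}
The estimate we need has no analog for $SL(2)$, where the $I$-Bessel function violates it.

\begin{prop}\label{prop:boundary}
If $L$ is sufficiently large, there is an $\e_0>0$ such that
\[
\int_{\Sigma_t\cap\mathcal B(x,\e_0)}|F|^2\ \ll\ \int_{\mathcal B(x,1)\cap\{\ell<t\}}|F|^2\ +\ \|dF\|^2_{C^2(\mathcal B(x,1))}
\]
for all smooth $F$, uniformly for large $t$ and $x\in\Sigma_t$. Here $\mathcal B$ denotes a ball in $X$.
\end{prop}

For a unit vector $\eta\in\mathfrak p$ orthogonal to $H$, put
\[
\xi=H+i\eta,\qquad q=\tr\xi^3,\qquad V=\xi^2-\gamma\xi,\qquad\gamma=\tr(\xi^2H).
\]
Then $\tr\xi^2=0$ and $\tr(VH)=0$, so $V$ is a complex tangent vector to $\Sigma$.

\begin{lem}\label{lem:algebra}
1) If $V=0$, then $\sqrt2H=\operatorname{diag}(1,0,-1)$ and $\sqrt2\eta=\pm(E_{13}+E_{31})$.

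2) There are absolute constants $c,C>0$ with $B_H(V)\ge c|V|^2-C|q|^{4/3}$.
\end{lem}

\begin{proof}
By Cayley-Hamilton $\xi^3=q/3$, and so
\begin{equation}\label{CH}
\xi V\ =\ q/3-\gamma V-\gamma^2\xi .
\end{equation}
If $V=0$, the eigenvalues of $\xi$ lie in $\{0,\gamma\}$. Since $\xi$ is traceless and nonzero, this forces $\gamma=0$ and $\xi^2=0$. Hence $\xi=zz^t$ for an isotropic vector $z$, and 1) follows.

By (\ref{CH}), $|\gamma|^2\ll|V|+|q|$. The eigenvalues of $\xi$ are $O(|q|^{1/3})$, so those of $V$ are $O(|q|^{2/3}+|V|^{1/2}|q|^{1/3})$. The size of any matrix is controlled by its eigenvalues and its off-diagonal part. Therefore $|V|\ll|V_{\rm off}|+|q|^{2/3}$. This proves 2) when $H$ stays away from the walls of the chamber.

By compactness, it remains to show that $q$ and $B_H(V)$ cannot both vanish when $H$ is on a wall. If they did, $V$ would be a nilpotent symmetric matrix commuting with $H$, and nonzero by 1). Thus $V=zz^t$, with $z$ an isotropic vector in the two-dimensional eigenspace of $H$. As $V$ commutes with $\xi$, it commutes with the real symmetric matrix $\eta$. Then $z$ and $\bar z$ are eigenvectors of $\eta$ with the same eigenvalue. This makes $\eta$ proportional to $H$, a contradiction.
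\end{proof}

Fix $L$ so large that, by (\ref{secondform}), part 2) holds with $B(V,\bar V)$ in place of $B_H(V)$. Extend $q$ and $V$ to $T^*\Sigma-0$ as homogeneous functions of degrees $3$ and $0$, so that $q=\tr\xi^3$ with $\xi=|\eta|H+i\eta$. Let $V_\nu$ denote the real and imaginary parts of the entries of $V$, and also pseudodifferential operators with these symbols. In terms of the ordinary Sobolev norms on $\Sigma$, put
\[
\mathcal N_m(f)\ =\ \|f\|_m+\sum_\nu\|V_\nu f\|_{m+1/2}.
\]

\begin{lem}\label{lem:subelliptic}
Let $\mathsf Q$ be a classical pseudodifferential operator on $\Sigma$ with principal symbol $q$. For every $m\in\R$ and all smooth $f$ supported in a fixed small coordinate patch,
\[
\mathcal N_m(f)\ \ll\ \|\mathsf Qf\|_{m-2}+\|f\|_{m-1/2}.
\]
\end{lem}

\begin{proof}
Conjugating by an elliptic operator, we may take $m=2$. Since $\tr\xi^2$ vanishes identically, any first derivative $\partial$ on $T^*\Sigma$ satisfies
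\begin{equation}\label{dq}
\partial q\ =\ 3|\eta|^2\tr(V\partial\xi).
\end{equation}
Choose normal coordinates $(x',x_5)$ for $X$ at a point of $\Sigma$, in which $\Sigma$ is the graph $x_5=\frac12B(x',x')+O(|x'|^3)$. Then
\[
\xi\ =\ \bigl(i\eta-|\eta|Bx',\ |\eta|+iB(x',\eta)\bigr)+O(|\eta||x'|^2).
\]
As $V$ is tangent to $\Sigma$, at the origin we get $\partial_\eta q=3i|\eta|^2V$ and $\partial_{x'}q=-3|\eta|^3BV$. Lemma~\ref{lem:algebra} and Young's inequality now show that, for every $\e>0$,
\begin{equation}\label{bracket}
\tfrac1i\{\bar q,q\}\ =\ 18|\eta|^5B(V,\bar V)\ \ge\ c|\eta|^5|V|^2-\e|q|^2-C_\e|\eta|^3 .
\end{equation}

Let $\tilde q$ be the full Weyl symbol of $\mathsf Q$, and $\varsigma$ that of $[\mathsf Q^*,\mathsf Q]$. By (\ref{dq}), $\varsigma=\frac1i\{\bar q,q\}+O(|\eta|^4|V|+|\eta|^3)$. After adjusting the constants, (\ref{bracket}) shows that the symbol
\[
\varsigma+2\e|\tilde q|^2+C\e|\eta|^4+C_\e|\eta|^3-c|\eta|^5|V|^2
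\]
is nonnegative for $|\eta|\ge1$. Where $|\eta|$ is large in terms of $\e$, its seminorms as a symbol of order $6$ are $O(\e)$. By the Fefferman-Phong inequality \cite[Theorem 18.6.8]{Hor3}, its quadratic form is therefore at least $-C\e\|f\|_2^2-C_\e\|f\|_{3/2}^2$. In the Weyl calculus, $\Op(2|\tilde q|^2)=\mathsf Q^*\mathsf Q+\mathsf Q\mathsf Q^*$ up to order $4$, and $\Op(|\eta|^5V_\nu^2)=\Op(|\eta|^{5/2}V_\nu)^2$ up to order $3$. Thus
\begin{equation}\label{FP}
c\sum_\nu\|V_\nu f\|_{5/2}^2\ \le\ (1+\e)\|\mathsf Qf\|_0^2-(1-\e)\|\mathsf Q^*f\|_0^2+C\e\|f\|_2^2+C_\e\|f\|_{3/2}^2 .
\end{equation}

Near a zero of $V$ on $|\eta|=1$, part 1) of Lemma~\ref{lem:algebra} gives $V_{12}=(i\eta_{12}\mp\eta_{23})/\sqrt2$ to first order. Up to constants, $\eta_{12}$ and $\eta_{23}$ are the symbols of the left-invariant vector fields $E_{12}$ and $E_{23}$, which are tangent to $\Sigma$. Their Poisson bracket is a nonzero multiple of $\eta_{13}\neq0$. So at every point of $T^*\Sigma-0$, either one of the operators $\Op(|\eta|^{5/2}V_\nu)$ is elliptic, or the commutator of two of them is elliptic of order $4$. G\aa rding's inequality and a microlocal partition of unity give
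\[
\|f\|_2^2\ \ll\ \sum_\nu\|V_\nu f\|_{5/2}^2+\|f\|_{3/2}^2 .
\]
Combining this with (\ref{FP}) for small $\e$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:boundary}]
Choose a smooth domain $U\subset\mathcal B(x,1)\cap\{\ell<t\}$ whose boundary agrees with $\Sigma$ near $x$. Take it so small that the Dirichlet problem for $\Delta-c_1$ is uniquely solvable. Write $F=F_0+F_1$ on $U$, where $F_0$ vanishes on $\partial U$ and $(\Delta-c_1)F_1=0$. Then $\|F_0\|_{H^4(U)}\ll\|dF\|_{C^2}$.

Let $f$ be the common boundary value of $F$ and $F_1$. The Dirichlet-to-Neumann map is a classical pseudodifferential operator with principal symbol $|\eta|$. Hence $\mathsf Qf=(D_2-c_2)F_1|_{\partial U}$ defines one with principal symbol $q$ near $x$. The trace theorems give
\[
\|\mathsf Qf\|_0\ \ll\ \|dF\|_{C^2},\qquad\|f\|_{-1/2}\ \ll\ \|F_1\|_{L^2(U)}\ \ll\ \|F\|_{L^2(U)}+\|dF\|_{C^2}.
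\]
Let $\zeta,\zeta'$ be cutoffs near $x$ with $\zeta'=1$ on a neighborhood of the support of $\zeta$. By (\ref{dq}), the principal symbol of $[\mathsf Q,\zeta]$ is a combination of the $V_\nu$. For $m\le0$, Lemma~\ref{lem:subelliptic} therefore gives
\[
\mathcal N_m(\zeta f)\ \ll\ \|\mathsf Qf\|_0+\mathcal N_{m-1/2}(\zeta'f)+\|f\|_{-1/2}.
\]
Apply this with $m=0$ and then with $m=-\frac12$, and note that $\mathcal N_{-1}\ll\|\cdot\|_{-1/2}$. We obtain $\|\zeta f\|_0\ll\|\mathsf Qf\|_0+\|f\|_{-1/2}$, which is the desired estimate. It is uniform in $x$ and $t$ because the functions $\ell-t$, translated from $x$ to the origin, form a precompact family in $C^\infty$ whose limits again satisfy (\ref{secondform}).
\end{proof}

\section{Proof of Theorem~\ref{thm:sl3}}\label{sec:proofsl3}

Let $F\in C^\infty(\G\bs X)$. Let $X_t$ be the complement in $\G\bs X$ of $\{\ell\ge t\}$, and put $J(t)=\int_{X_t}|F|^2$. Then $J'(t)\asymp\int_{\G\bs\Sigma_t}|F|^2$. Integrate Proposition~\ref{prop:boundary} over $x\in\G\bs\Sigma_t$ and interchange the integrals. The area of $\Sigma_t$ in any unit ball is bounded above, and its area in $\mathcal B(x,\e_0)$ is bounded below for $x\in\Sigma_t$. The result is that
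\begin{equation}\label{gronwall}
J'(t)\ \le\ CJ(t)+C\|dF\|^2_{C^2(X_{t+C})},\qquad t\ge t_0 .
\end{equation}

If $dF\in\E^{(1)}$, Gronwall's lemma gives $J(t)\ll\exp(C'e^t)$. Since $e^\ell\asymp h$ and $(\Delta-c_1)F\in\E$, elliptic regularity on unit balls shows that $F\in\E$. This is the injectivity of $H^1(\E)\to H^1(C^\infty(\G\bs X))$. The target is then infinite-dimensional by Theorem~\ref{thm:main}.

For arbitrary $F$, (\ref{gronwall}) and elliptic regularity bound every $C^\infty$ seminorm of $F$ by a seminorm of $dF$ plus a multiple of $\|F\|_{L^2(X_{t_0})}$. Restriction to $L^2(X_{t_0})$ is a compact operator. It follows that $d$ has closed range on $C^\infty(\G\bs X)$, so $H^1$ is Hausdorff.\hfill$\square$

\begin{proof}[Proof of Corollary~\ref{cor:germs}]
Since $\lambda$ is arbitrary, it suffices to produce germs with parameter $-\lambda$. Let $\mathcal V\subset H^1(\E)$ be a finite-dimensional subspace containing $H^1(\M)$. By Theorem~\ref{thm:sl3} and the Hahn-Banach theorem, each functional on $\mathcal V/H^1(\M)$ is induced by a continuous functional $\Lambda$ on $C^\infty(\G\bs X)^{(1)}$ which vanishes on coboundaries. Thus $\Lambda$ is a pair of compactly supported distributions, and it kills every cocycle in $\M^{(1)}$.

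The image of $d:\M^{(1)}\to\M$ has finite codimension. By the open mapping theorem, $\Lambda=\phi\circ d$ on $\M^{(1)}$ for some continuous functional $\phi$ on $\M$. Outside the support of $\Lambda$, $\phi$ is a joint eigenfunction with parameter $-\lambda$. It decreases rapidly, as was noted before (\ref{top}).

If $\phi$ vanishes near infinity, then $\Lambda=\phi\circ d$ on all smooth cochains, and so $\Lambda$ vanishes on $\mathcal V$. Linearly independent functionals therefore give linearly independent germs. By Theorem~\ref{thm:main}, the dimension of $\mathcal V/H^1(\M)$ can be taken arbitrarily large.
\end{proof}

\end{document}
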